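\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}
\newtheorem{Acorollary}[Atheorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\GE}{\operatorname{GE}}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\U}{\operatorname{Um}}
\newcommand{\V}{\operatorname{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nielsen}{\mathfrak n}
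\newcommand{\ia}{\mathfrak a}
\newcommand{\ic}{\mathfrak c}
\newcommand{\ip}{\mathfrak p}
\newcommand{\gb}{\mathbf g}
\newcommand{\xb}{\mathbf x}
\newcommand{\yb}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\mO}{\mathcal O}
\newcommand{\ZX}{\Z[X^{\pm1}]}

\title[Generators of Abelian-by-cyclic groups]{Generators of $\SL_2(\ZX)$ and of Abelian-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\SL_2(\ZX)$ is generated by elementary matrices, and hence is finitely generated. This answers a question of Bachmuth and Mochizuki. We deduce a classification, up to Nielsen equivalence, of the generating $n$-tuples of every finitely generated Abelian-by-cyclic group, split or not, for every $n\ge2$. The invariants are a determinant and a class in a special Whitehead group. In particular, if $R$ is a quotient of the integral group ring of a cyclic group $C$, the Nielsen classes of generating triples of $R\rtimes C$ correspond bijectively to $\SK_1(R)$. All generating triples of $\Z\wr\Z$ are Nielsen equivalent.
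\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nielsen equivalence and matrices over Laurent polynomials}
Let $G$ be a finitely generated group, let $\rk(G)$ be the least size of a generating set, and let $\V_n(G)\subset G^n$ be the set of \emph{generating $n$-vectors}. A \emph{Nielsen move} replaces one component $g_i$ of such a vector by $g_i^{-1}$, or by $g_jg_i$ with $j\ne i$. These moves generate \emph{Nielsen equivalence}, whose classes are the orbits of the automorphism group of the free group $F_n$. We write $\nielsen_n(G)$ for the number of classes.

In this article $G$ has an Abelian normal subgroup $M$ with cyclic quotient $C=\langle a\rangle$:
\begin{equation}\label{EqExt}
0\longrightarrow M\longrightarrow G\overset{\sigma}{\longrightarrow}C\longrightarrow1.
\end{equation}
For split extensions, Guyot \cite{Guy16} set out to describe the classes when $n$ is $\rk(G)$, $\rk(G)+1$ or $\rk(G)+2$, larger values being covered by Evans \cite[Theorem 4.9]{Eva93}. For infinite $C$, he reduced the question to an orbit problem for generating vectors of the $\Z[C]$-module $M$. His main theorem concerns $G=R\rtimes C$, where $R$ is a quotient ring of $\Z[C]$. It gives a complete invariant for pairs and shows that $\nielsen_4(G)=1$. For triples, he proved that $\nielsen_3(G)=1$ provided $\SL_2(R)$ equals its elementary subgroup $\E_2(R)$, and that in general the classes surject onto $\SK_1(R)$.

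Triples remained unclassified even for $\Z\wr\Z$. Guyot showed that $\nielsen_3(\Z\wr\Z)=1$ is equivalent to $\SL_2(A)=\E_2(A)$, where
$$A=\ZX.$$
Whether this equality holds was asked by Bachmuth and Mochizuki \cite{BM82}; see also \cite{Abr08}. Suslin proved that $\SL_n(A)=\E_n(A)$ for $n\ge3$ \cite{Sus77}. For $n=2$ the equality fails over $\Z[X]$ \cite{Coh66}, over $\Z[X^{\pm1},Y^{\pm1}]$ \cite{BM82} and over $\Q[X^{\pm1},Y^{\pm1}]$ \cite{Abr08,IS26}. The group $\SL_2(A)$ is not finitely presented \cite{KM97,BW06}, and to our knowledge its finite generation was also open.

\subsection{Main results}
Our first theorem answers the question.

\begin{Atheorem}[Section \ref{SecGE}]\label{ThA}
We have $\SL_2(\ZX)=\E_2(\ZX)$. In particular, this group is finitely generated.
\end{Atheorem}

The proof is a descent on rational planes in $\Q[X^{\pm1}]^2$, driven by Minkowski's theorem on linear forms.

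We need some notation for the second theorem, in which \eqref{EqExt} need not split. Let $I_G$ be the augmentation ideal of $\Z[G]$. The \emph{Alexander module} of \eqref{EqExt} is $N=\Z[C]\otimes_{\Z[G]}I_G$. Set
$$\partial g=1\otimes(g-1)\in N,\qquad \Lambda_i=\Z[C]/\Fitt_i(N),$$
where $\Fitt_i$ is the $i$-th Fitting ideal. The letter $T$ denotes the image of $\pm C$ in any quotient of $\Z[C]$.

Let $r=\rk(G)$. For $\gb\in\V_r(G)$, the element $\partial g_1\wedge\dots\wedge\partial g_r$ is a basis of $\bigwedge^rN$ over $\Lambda_{r-1}$. Comparing it with the basis given by a fixed $\gb_0\in\V_r(G)$ defines
$$\Delta(\gb)\in\Lambda_{r-1}^\times/T.$$
Nielsen invariants of this kind are due to Lustig and Moriah \cite{LM93}. For $r\ge2$, consider the matrices in $\GL_r(\Lambda_{r-2})$ which have determinant in $T$ and fix the image of $\partial\gb$ in $(N\otimes\Lambda_{r-2})^r$. Let $\Omega(\gb)$ be the image of this group in $\SK_1(\Lambda_{r-2})$ (see Section \ref{SecNotation}).

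\begin{Atheorem}[Theorems \ref{ThModules} and \ref{ThAlexander}]\label{ThB}
Let $G$ be any finitely generated extension \eqref{EqExt}, let $r=\rk(G)$ and let $n\ge\max(r,2)$.
\begin{itemize}
\item[$(i)$] If $n\ge r+2$, then $\nielsen_n(G)=1$.
\item[$(ii)$] If $n=r+1$, the Nielsen classes are in bijection with $\SK_1(\Lambda_{r-1})$. This group is trivial if $C$ is finite.
\item[$(iii)$] If $n=r$, then $\Delta$ maps the set of Nielsen classes onto $\Lambda_{r-1}^\times/T$. The fibre through $\gb$ is in bijection with $\SK_1(\Lambda_{r-2})/\Omega(\gb)$. The map is bijective if $C$ is finite or $r=2$.
\end{itemize}
\end{Atheorem}

When $C$ is infinite we have $\Lambda_i=A/\Fitt_{i-1}(M)$, so the answer can be read from a presentation of $M$. Earlier descriptions of the orbits of generating vectors of modules, in \cite{Guy20a,Guy20b}, concern two-generated ideals or rings such as Dedekind domains and elementary divisor rings. We do not give a closed formula for $\Omega(\gb)$, and we do not study $\operatorname{T}$-systems.

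\subsection{Applications}
We can now complete the main theorem of \cite{Guy16}, with no hypothesis on $R$.

\begin{Acorollary}\label{CorC}
Let $G=R\rtimes C$, where $R$ is a quotient ring of $\Z[C]$. Then $\nielsen_3(G)=|\SK_1(R)|$. Every generating triple is Nielsen equivalent to a triple $(u,v,a)$ with $(u,v)$ a unimodular row over $R$, and the Mennicke symbol of $(u,v)$ is a complete invariant.
\end{Acorollary}

\begin{Acorollary}\label{CorD}
We have $\nielsen_n(\Z\wr\Z)=1$ for every $n\ge2$.
\end{Acorollary}

The bound $r+2$ in Theorem \ref{ThB} is optimal, already for polycyclic groups.

\begin{Acorollary}\label{CorE}
For every $k$, there is a two-generated group of the form $\Z^d\rtimes\Z$ with at least $k$ Nielsen classes of generating triples.
\end{Acorollary}

Section \ref{SecPrelim} fixes notation and lists the results we quote. Theorem \ref{ThA} is proved in Section \ref{SecGE}, which uses none of the quoted $K$-theory. Section \ref{SecModules} classifies generating vectors of modules over quotients of $A$. Section \ref{SecNielsen} transfers this classification to groups and proves Theorem \ref{ThB} and the corollaries.

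\section{Preliminary results}\label{SecPrelim}

\subsection{Notation and definitions}\label{SecNotation}
Rings are commutative with identity. For a ring $S$, the group $\GE_n(S)$ is generated by $\E_n(S)$ and the invertible diagonal matrices. By Whitehead's lemma, $\GL_n(S)=\GE_n(S)$ if and only if $\SL_n(S)=\E_n(S)$. If this holds for all $n$, then $S$ is a \emph{$\GE$-ring}. The group $\SK_1(S)$ is the quotient $\SL(S)/\E(S)$ of the stable groups. The homomorphism
$$\omega:\GL_n(S)\to\SK_1(S)$$
sends $g$ to the class of $\diag(g,\det(g)^{-1})$. It is trivial on triangular matrices. The \emph{Mennicke symbol} of a unimodular row $(u,v)$ is $\omega(g)$, for any $g\in\SL_2(S)$ with first row $(u,v)$.

If $S$ is a quotient of $A$, we let $T\subset S^\times$ be generated by $-1$ and $X$. We let $\Gamma_n(S)$ be generated by $\E_n(S)$ and the diagonal matrices with entries in $T$. We regard $\Z[C]$ as a quotient of $A$ through $X\mapsto a$.

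For an $S$-module $N$, we write $\U_n(N)$ for the set of rows $\xb\in N^n$ which generate $N$. The \emph{relations} of $\xb$ are the columns $k\in S^n$ with $\xb k=0$. The ideal $\Fitt_{n-j}(N)$ is generated by the $j\times j$ minors of matrices whose columns are relations. The module $\bigwedge^nN$ is free over $S/\Fitt_{n-1}(N)$ on $x_1\wedge\dots\wedge x_n$. For $\yb\in\U_n(N)$ we define the unit $\det_\xb(\yb)$ of this ring by
$$y_1\wedge\dots\wedge y_n={\det}_\xb(\yb)\,x_1\wedge\dots\wedge x_n.$$

\subsection{Quoted results on rings}

\begin{theorem}\label{ThQuoted}
Let $S$ be a finitely generated ring of Krull dimension at most $2$.
\begin{itemize}
\item[$(i)$] \textup{(Bass \cite{Bas68})} If $n\ge3$ and $(c_1,\dots,c_n,b)$ is unimodular over $S$, then $c+bz$ is unimodular for some $z\in S^n$.
\item[$(ii)$] \textup{(Vaserstein \cite[Corollary 18.1.2]{VS76}; see also \cite{MMR88})} The group $\E_n(S)$ acts transitively on $\U_n(S)$ for every $n\ge3$.
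\item[$(iii)$] \textup{(Serre, Seshadri, Swan; see \cite{Bas68,Lam06})} If $S$ is a quotient of $A$, every projective $S$-module of constant finite rank with trivial determinant is free.
\item[$(iv)$] \textup{(Guyot \cite[Theorem A]{Guy18})} If $S$ is a quotient of $\Z[C]$ with $C$ finite cyclic, then $S$ is a $\GE$-ring.
\end{itemize}
\end{theorem}

Assertion $(iii)$ combines the freeness of projective $A$-modules with Serre's splitting theorem for the proper quotients of $A$, whose dimension is at most $1$.

\subsection{Lattices of rank two}
The \emph{Farey graph} of a lattice of rank two has the primitive vectors, up to sign, as vertices and the bases as edges. It is connected, and the vertices $w+jv$ ($j\in\Z$) adjacent to a vertex $v$ form a path. Hence \emph{it remains connected when a set of pairwise non-adjacent vertices is removed}.

\begin{lemma}\label{LemMinkowski}
Let $L\subset\mathbb R^2$ be a lattice of covolume $1$ with no non-zero vector in the open square $(-1,1)^2$. Then $(1,0)$ or $(0,1)$ is a primitive vector of $L$.
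\end{lemma}

\begin{proof}
By Minkowski's theorem on linear forms, $L$ contains a non-zero vector $(x,y)$ with $|x|\le1$ and $|y|<1$. So it contains some $(1,\beta)$ with $|\beta|<1$, and likewise some $(\alpha,1)$ with $|\alpha|<1$. These vectors are primitive, by the hypothesis on the square. Their determinant $1-\alpha\beta$ is an integer, so $\alpha\beta=0$.
\end{proof}

\section{Elementary generation of $\SL_2(\ZX)$}\label{SecGE}

In this section we prove Theorem \ref{ThA}. Set $A_\Q=\Q[X^{\pm1}]$ and $V=A^2\subset V_\Q=A_\Q^2$. Two bases of $V$ are related by elementary operations over the Euclidean ring $A_\Q$. We shall attach a complexity to the intermediate bases and lower its maximum until they are all integral. The planes defined below can be viewed as vertices of the product of two trees used by Bux and Wortman \cite{BW06}, although we will not need this.

\subsection{Planes and their complexity}
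A \emph{plane} is the $\Q$-span $W$ of an $A_\Q$-basis of $V_\Q$. A \emph{point} of $W$ is a submodule $\xi=A_\Q v$ with $0\ne v\in W$. The points of $W$ correspond to its lines, through $\xi\mapsto\xi\cap W$. The planes $X^jW$, $j\in\Z$, have the same points and we identify them. Multiplication by $X^j$ transports all the objects defined below.

We have $V_\Q=\bigoplus_jX^jW$. Put $W_{>0}=\bigoplus_{j>0}X^jW$ and $V_{>0}=V\cap W_{>0}$, and similarly for $\ge0$, $<0$ and $\le0$. Define
$$P=V/(V_{>0}+V_{<0}),\qquad L^+=V_{\ge0}/V_{>0},\qquad L^-=V_{\le0}/V_{<0}.$$
Then $L^+$ and $L^-$ are subgroups of $P$. For each $u\in V$, the vector $X^ju$ lies in $V_{>0}+V_{<0}$ when $|j|$ is large, so $P$ is a finitely generated Abelian group. Every vector of $V_\Q$ has a positive integer multiple in $V$. Hence the constant term map $P\to W$ has finite kernel and maps $L^+$ and $L^-$ isomorphically onto lattices of $W$. We use the same symbols for these lattices.

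The finite group
$$Q(W)=P/L^+=V/(V_{\ge0}+V_{<0})$$
is isomorphic to $P/L^-=V/(V_{>0}+V_{\le0})$, through multiplication by $X$. It follows that \emph{the lattices $L^+$ and $L^-$ have the same covolume in $W$}. We normalize the area $|v\wedge w|$ on $W$ so that this covolume is $1$.

The \emph{height} of $W$ is $h(W)=|Q(W)|$. If $h(W)>1$, let $p$ be the least prime factor of $h(W)$ and put $d(W)=\dim_{\F_p}Q(W)/pQ(W)$. If $h(W)=1$, put $d(W)=0$. The \emph{complexity} of $W$ is
$$\kappa(W)=(h(W),d(W)).$$
Complexities are well-ordered lexicographically. The substitution $X\mapsto X^{-1}$ preserves $\kappa$ and exchanges the signs $+$ and $-$. We refer to this as \emph{symmetry}.

\begin{lemma}\label{LemHeightOne}
We have $h(W)=1$ if and only if $W$ is spanned by an $A$-basis of $V$.
\end{lemma}

\begin{proof}
If $V=V_{\ge0}\oplus V_{<0}$, then multiplying by powers of $X$ shows that $V$ contains all truncations of its elements. Thus $V=\bigoplus_jX^j(V\cap W)$, and a $\Z$-basis of $V\cap W$ is an $A$-basis of $V$. The converse is clear.
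\end{proof}

\begin{lemma}\label{LemLines}
If $h(W)>1$, the images of $L^+$ and $L^-$ in $P/pP$ are two distinct lines. In particular $\dim P/pP=d(W)+1$.
\end{lemma}

\begin{proof}
Both images have codimension $d(W)\ge1$. Suppose they are equal. Then $U=pV+V_{\ge0}+V_{<0}$ equals $pV+V_{>0}+V_{\le0}=XU$, so $U$ is an $A$-submodule of $V$. Each $u\in V$ has a multiple $X^ju$ in $U$, so $U=V$. This contradicts $d(W)\ge1$. The images are therefore distinct, and of the same dimension, $1$ or $2$.

Suppose this dimension is $2$, that is, $L^+\cap pP=pL^+$. The subgroups $V_{\ge0}$ and $V_{<0}$ are saturated in $V$, so their reductions modulo $p$ embed in $V/pV$. Let $K$ be the intersection of these reductions. The snake lemma, applied to multiplication by $p$ on
$$0\to V_{\ge0}\oplus V_{<0}\to V\to Q(W)\to0,$$
identifies $K$ with the subgroup of $Q(W)$ killed by $p$. So $K$ is finite and non-zero. Let $u\in V_{\ge0}$ reduce into $K$. Then $u\in V_{<0}+pV$, so the class of $u$ in $P$ lies in $L^+\cap pP=pL^+$. Hence $u\in V_{>0}+pV$, and $X^{-1}u$ also reduces into $K$. But the free $\F_p[X^{\pm1}]$-module $V/pV$ has no finite non-zero subgroup stable under $X^{-1}$.
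\end{proof}

For a point $\xi$ of $W$, let $\xi^\pm$ be a primitive vector of $L^\pm$ on the line $\xi\cap W$. It is unique up to sign. When $h(W)>1$, we set $\eps_W^\pm(\xi)=1$ if $\xi^\pm\in pP$, and $\eps^\pm_W(\xi)=0$ otherwise. Lemma \ref{LemLines} has the following consequence.
\begin{equation}\label{EqBasis}
\text{At most one vector of a basis of $L^+$, or of $L^-$, lies in $pP$.}
\end{equation}
In particular, every primitive vector $v$ of $L^\pm$ can be completed to a basis by a vector outside $pP$: if $(v,w)$ is a basis, one of $w$ and $w+v$ will do.

\subsection{Neighbouring planes}
Let $\xi=A_\Q v$ and $\eta=A_\Q w$ be distinct points of $W$, with $v,w\in W$. The plane
$$W[\xi,\eta]=\Q v+\Q Xw$$
is called a \emph{neighbour} of $W$. Both $\xi$ and $\eta$ are points of it. If $W'=W[\xi,\eta]$, then $W'[\eta,\xi]=XW$, so $W$ is in turn a neighbour of $W'$.

\begin{lemma}\label{LemNeighbour}
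Let $W'=W[\xi,\eta]$. Then the following hold.
\begin{itemize}
\item[$(i)$] $h(W')=h(W)\,|\xi^+\wedge\eta^-|$, where the vectors and the area are those of $W$.
\item[$(ii)$] If $h(W')=h(W)>1$, then $d(W')=d(W)-1+\eps^+_W(\xi)+\eps^-_W(\eta)$.
\item[$(iii)$] If $\kappa(W')=\kappa(W)$ and $h(W)>1$, then $\eps^-_{W'}(\xi)=\eps^+_W(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use primes for the objects attached to $W'$. We have
\begin{equation}\label{EqFiltration}
W'_{\ge0}=\Q v+W_{>0},\qquad W'_{<0}=\Q w+W_{<0}.
\end{equation}
So $V'_{\ge0}$ is the preimage of $\Z\xi^+$ in $V_{\ge0}$, and $V'_{<0}$ is the preimage of $\Z\eta^-$ in $V_{\le0}$. Therefore
$$Q(W')=P/(\Z\xi^++\Z\eta^-).$$
Comparing with $Q(W)=P/L^+$ gives $(i)$, and Lemma \ref{LemLines} gives $(ii)$.

For $(iii)$, note that $P/\Z\xi^+=V/(V'_{\ge0}+V_{<0})$. Since $\Q v+W'_{<0}=W_{\le0}$, the quotient of $P'$ by the vector $\xi^-$ of $W'$ is $V/(V'_{>0}+V_{\le0})$. Multiplication by $X$ identifies these two groups. Their reductions modulo $p$ have dimensions $d(W)+\eps^+_W(\xi)$ and $d(W')+\eps^-_{W'}(\xi)$ respectively.
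\end{proof}

Let $h(W)>1$. A point $\xi$ of $W$ is \emph{balanced} if $\xi^+=\pm\xi^-$ as vectors of $W$. It is \emph{singular} in $W$ if it is balanced and $\eps^+_W(\xi)=\eps^-_W(\xi)=1$. Otherwise it is \emph{regular} in $W$.

\begin{lemma}\label{LemRegular}
Let $W'=W[\xi,\eta]$, with $h(W)>1$.
\begin{itemize}
\item[$(i)$] If $\kappa(W')<\kappa(W)$, then $\xi$ is regular in $W$.
\item[$(ii)$] If $\kappa(W')=\kappa(W)$, then one of $\xi$, $\eta$ is regular in both $W$ and $W'$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$. If $\xi$ is singular, then $|\xi^+\wedge\eta^-|=|\xi^-\wedge\eta^-|$ is a positive integer and $\eps^+_W(\xi)=1$. Lemma \ref{LemNeighbour} then gives $\kappa(W')\ge\kappa(W)$.

$(ii)$. By Lemma \ref{LemNeighbour}.$ii$, one of $\eps^+_W(\xi)$ and $\eps^-_W(\eta)$ is zero. By Lemma \ref{LemNeighbour}.$iii$, applied to $W'=W[\xi,\eta]$ and to $W=W'[\eta,\xi]$, these numbers equal $\eps^-_{W'}(\xi)$ and $\eps^+_{W'}(\eta)$ respectively.
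\end{proof}

\subsection{Bypassing a plane}
The next proposition is the descent step.

\begin{proposition}\label{PropPlane}
Let $h(W)>1$. Any two regular points of $W$ are joined by a finite sequence of points in which consecutive terms lie on a common plane of complexity less than $\kappa(W)$.
\end{proposition}

\begin{proof}
Say that two points are \emph{linked} if they are joined by such a sequence. This is an equivalence relation. Distinct points $\xi,\eta$ of $W$ are linked as soon as $W[\xi,\eta]$ or $W[\eta,\xi]$ has smaller complexity than $W$.

Suppose first that $L^+=L^-$ as lattices in $W$. By \eqref{EqBasis}, the singular points are pairwise non-adjacent in the Farey graph of this lattice. So it suffices to link two adjacent regular points $\xi,\eta$. Both $W[\xi,\eta]$ and $W[\eta,\xi]$ have height $h(W)$. If $\eps^+(\xi)=\eps^-(\eta)=0$, the first has smaller complexity than $W$, by Lemma \ref{LemNeighbour}.$ii$. If $\eps^+(\xi)=1$, then $\eps^-(\xi)=0$ by regularity and $\eps^+(\eta)=0$ by \eqref{EqBasis}, so the second has smaller complexity. If $\eps^-(\eta)=1$, then $\eps^+(\eta)=\eps^-(\xi)=0$ for the same reasons, with the same conclusion.

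Suppose now that $L^+\ne L^-$. As the covolumes agree, the balanced points are pairwise non-adjacent in the Farey graph of $L^+$, and also in that of $L^-$. Let $\xi_1,\xi_2$ be unbalanced points which are adjacent for $L^+$. Apply Lemma \ref{LemMinkowski} to $L^-$, in the coordinates given by the basis $(\xi_1^+,\xi_2^+)$. Neither basis vector is a primitive vector of $L^-$, so there is a point $\eta$ of $W$ with
$$|\xi_1^+\wedge\eta^-|<1,\qquad|\xi_2^+\wedge\eta^-|<1.$$
For each $i$, either $\eta=\xi_i$ or $h(W[\xi_i,\eta])<h(W)$. Thus $\xi_1$ and $\xi_2$ are linked. It follows that all unbalanced points are linked.

Finally, let $\xi$ be balanced and regular. By symmetry we may assume $\eps^+(\xi)=0$. Choose $\eta$ such that $(\xi^-,\eta^-)$ is a basis of $L^-$ and $\eps^-(\eta)=0$. Then $\eta$ is unbalanced, and $\kappa(W[\xi,\eta])=(h(W),d(W)-1)$. So $\xi$ is linked to an unbalanced point.
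\end{proof}

\subsection{The planes through a point}
Singular points are dealt with by the following result.

\begin{proposition}\label{PropPoint}
Two planes $W,\widetilde W$ with a common point are joined by a finite sequence of planes in which consecutive terms are neighbours and all terms have complexity at most $\max(\kappa(W),\kappa(\widetilde W))$.
\end{proposition}

\begin{proof}
Let $\xi$ be the common point. Choose a generator $s\in V$ of $\xi$ which is not divisible in $V$ by any prime number, and complete it to a basis $(s,w_0)$ of $V_\Q$. Each plane through $\xi$ has a representative containing $s$, of the form
$$W(k,f)=\Q s+\Q X^k(w_0+fs),\qquad k\in\Z,\quad f=\textstyle\sum_jf_jX^j\in A_\Q.$$
This plane does not depend on the coefficient $f_{-k}$. A \emph{step up} is a passage from a plane $W$ through $\xi$ to some $W[\xi,\eta]$. Equivalently, it leads from $W(k,f)$ to $W(k+1,f)$, after a change of $f_{-k}$. A \emph{step down} is the reverse of a step up. Symmetry exchanges the two.

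The class of $s$ in $P$ lies in $L^+\cap L^-$. With suitable signs we can write
$$s=m^+\xi^+=m^-\xi^-\quad\text{in }P,$$
for positive integers $m^\pm=m^\pm(W)$. Explicitly,
\begin{equation}\label{EqM}
\tfrac1{m^+}\Z=\{c\in\Q:\ V\cap(cs+W_{>0})\ne\emptyset\},
\end{equation}
and similarly for $m^-$ with $W_{<0}$. We establish three facts.

(a) \emph{The integer $m^+(W(k,f))$ depends only on $k$ and the $f_j$ with $j<-k$. The integer $m^-(W(k,f))$ depends only on $k$ and the $f_j$ with $j>-k$.} Indeed, this is true of the subspaces $W(k,f)_{>0}$ and $W(k,f)_{<0}$ respectively.

(b) \emph{For a step up from $W$ to $W'=W[\xi,\eta]$, the integer $m^+(W')$ divides $m^+(W)$, and}
$$m^-(W')=m^-(W)\,|\xi^-\wedge\eta^-|,\qquad h(W')=h(W)\,\frac{m^-(W')}{m^+(W)}.$$
The divisibility follows from \eqref{EqM} and $W'_{>0}\subset W_{>0}$. By \eqref{EqFiltration}, a vector $cs$ lies in the lattice $L^-$ of $W'$ if and only if $cs\in L^-+\Q\eta^-$, computed in $W$. The projection of $L^-$ to $\Q s$ along $\eta^-$ is generated by $\xi^-/|\xi^-\wedge\eta^-|$. This gives the first formula. The second then follows from Lemma \ref{LemNeighbour}.$i$.

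(c) \emph{Along any infinite sequence of steps up, $m^+$ is eventually equal to $1$.} The steps leading up to level $k$ change only coefficients $f_j$ with $j>-k$. So by (a), it suffices to show that $m^+(W(k,0))=1$ for large $k$.

The two coordinates of $s$ generate the unit ideal of the Laurent series ring $\Z((X))$. Indeed, the ideal they generate contains a positive integer. A maximal ideal containing it would therefore be $\ell\,\Z((X))$ for a prime $\ell$, because $\F_\ell((X))$ is a field; but $s\notin\ell V$. Hence there is an $A$-linear map $\lambda:V\to\Z((X))$ with $\lambda(s)=1$. Extend it to $V_\Q$. For large $k$, it maps $W(k,0)_{>0}$ into $X\Q[[X]]$. If $u\in V\cap(cs+W(k,0)_{>0})$, then $c$ is the constant term of $\lambda(u)$, so $c\in\Z$. This proves (c).

Call a step up \emph{good} if $(\xi^-,\eta^-)$ is a basis of $L^-$ and, when $h(W)>1$, also $\eps^-_W(\eta)=0$. A good step up from $W$ always exists, and it preserves $m^-$. If $m^+(W)\ge m^-(W)$, it does not increase $\kappa$, by (b) and Lemma \ref{LemNeighbour}.$ii$. Good steps down are defined by symmetry.

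Call a plane through $\xi$ \emph{minimal} if $m^+=m^-=1$. Suppose $W$ is not minimal. By symmetry we may assume $m^+\ge m^-$, so that $m^+>1$. Take good steps up until $m^+$ drops, which happens by (c). This lowers $m^++m^-$, and no step increases $\kappa$. By induction we reach a minimal plane without increasing $\kappa$.

A step up between two minimal planes preserves $\kappa$. It preserves $h$ by (b). If $h>1$, then $s=\xi^+=\xi^-$ in $P$, so $s\in pP$ by Lemma \ref{LemLines}. Thus $\eps^+(\xi)=\eps^-(\xi)=1$. By (b), the pair $(\xi^-,\eta^-)$ is a basis, so $\eps^-(\eta)=0$ by \eqref{EqBasis}. Lemma \ref{LemNeighbour}.$ii$ now shows that $d$ is preserved.

It remains to join any two minimal planes $W(k,f)$ and $W(\tilde k,\tilde f)$ by steps through minimal planes. Choose $l\ge|k|,|\tilde k|$ such that $f$ and $\tilde f$ are supported in degrees $[-l,l]$. Good steps preserve minimality, by (b). Move the first plane down to level $-l$ and the second up to level $l$, by good steps. This gives minimal planes $W(-l,g)$ and $W(l,\tilde g)$, with $g$ and $\tilde g$ still supported in $[-l,l]$. For $-l\le i\le l$, let $g^{(i)}$ agree with $g$ in degrees $<-i$ and with $\tilde g$ in degrees $\ge-i$. The planes $W(i,g^{(i)})$ form a sequence of steps up from $W(-l,g)$ to $W(l,\tilde g)$. By (a) and (b),
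$$m^+(W(i,g^{(i)}))=m^+(W(i,g))\ \text{ divides }\ m^+(W(-l,g))=1,$$
and likewise $m^-(W(i,g^{(i)}))$ divides $m^-(W(l,\tilde g))=1$. So all these planes are minimal.
\end{proof}

\subsection{Proof of Theorem \ref{ThA}}
A \emph{chain} is a finite sequence of planes in which consecutive terms have a common point. Let $\gamma\in\GL_2(A)$. The planes spanned by the columns of $1$ and of $\gamma$ have height $1$. They are joined by a chain, because $\GL_2(A_\Q)=\GE_2(A_\Q)$, and an elementary operation or the rescaling of one vector leaves the other vector of a basis unchanged. Choose such a chain whose largest complexity $\kappa$ is as small as possible.

Suppose $\kappa>(1,0)$. By Proposition \ref{PropPoint}, we may assume that the chain $W_0,\dots,W_m$ consists of successive neighbours. By Lemma \ref{LemRegular}, we can choose for each $i$ a common point $\xi_i$ of $W_{i-1}$ and $W_i$ which is regular in whichever of these two planes have complexity $\kappa$. If $\kappa(W_i)=\kappa$, then $0<i<m$, and both $\xi_i$ and $\xi_{i+1}$ are regular in $W_i$. Proposition \ref{PropPlane} lets us replace $W_i$ by a sequence of planes of smaller complexity leading from $\xi_i$ to $\xi_{i+1}$. The sequence is empty if $\xi_i=\xi_{i+1}$. Doing this for all such $i$ gives a chain with smaller maximum, a contradiction.

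So every plane of the chain has height $1$. By Lemma \ref{LemHeightOne}, such a plane is spanned by the columns of a matrix $g\in\GL_2(A)$. This matrix is unique up to right multiplication by $\GL_2(\Z)$ and by powers of $X$. The plane therefore determines a coset $g\GE_2(A)$. If two such planes share a point $\xi$, we can choose their matrices $g,g'$ so that both first columns generate the $A$-module $V\cap\xi$. Then $g^{-1}g'$ is triangular, so the two cosets agree. Hence $\gamma\in\GE_2(A)$, and $\SL_2(A)=\E_2(A)$.

This group is generated by $\diag(X,X^{-1})$ and the four elementary matrices with off-diagonal entry $1$ or $X$. \qed

\section{Generating vectors of modules}\label{SecModules}

Throughout this section $B$ is a quotient of $A$. Theorems \ref{ThA} and \ref{ThQuoted}.$ii$ show that $A$ is a $\GE$-ring.

\subsection{Stability of $\SK_1$}
The first lemma is the usual passage to the double of a ring along an ideal.

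\begin{lemma}\label{LemDouble}
Let $\ia$ be an ideal of $B$ and let $n\ge3$. Let $c\in B^n$ be a unimodular column congruent modulo $\ia$ to the basis vector $e_i$. Then $c=ge_i$ for some $g\in\E_n(B)$ with $g\equiv1\bmod\ia$.
\end{lemma}

\begin{proof}
The ring $D=\{(b,b')\in B^2:b\equiv b'\bmod\ia\}$ is a finite $B$-module. So it is a finitely generated ring of dimension at most $2$. The column $(c,e_i)$ is unimodular over $B^2$, which is integral over $D$, hence it is unimodular over $D$. By Theorem \ref{ThQuoted}.$ii$, it equals $(g_1e_i,g_2e_i)$ for some $(g_1,g_2)\in\E_n(D)$. Take $g=g_1g_2^{-1}$.
\end{proof}

\begin{proposition}\label{PropSK}
For every $n\ge2$, the homomorphism $\omega:\SL_n(B)\to\SK_1(B)$ is surjective, with kernel $\E_n(B)$.
\end{proposition}

\begin{proof}
Surjectivity follows from Theorem \ref{ThQuoted}.$ii$. Write $B=A/\ia$ and let $g$ lie in the kernel. For some $k\ge0$, the matrix $\diag(g,1_k)$ is a product of elementary matrices, so it lifts to $\SL_{n+k}(A)$. If $k\ge1$, Lemma \ref{LemDouble} allows us to choose a lift whose last column is $e_{n+k}$. Its upper left block is a lift of $\diag(g,1_{k-1})$ to $\SL_{n+k-1}(A)$. By induction, $g$ lifts to $\SL_n(A)=\E_n(A)$.
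\end{proof}

\subsection{Reduction modulo a Fitting ideal}
Fix a $B$-module $N$, an integer $n\ge2$ and $\xb\in\U_n(N)$. Set
$$I=\Fitt_{n-1}(N),\qquad J=\Fitt_{n-2}(N),\qquad S=B/J.$$

\begin{lemma}\label{LemCongruent}
Let $\ia$ be an ideal such that $\ia N\subset\langle x_1,\dots,x_{n-2}\rangle$. If $\yb\in\U_n(N)$ is congruent to $\xb$ modulo $\ia N$, then $\yb\in\xb\E_n(B)$.
\end{lemma}

\begin{proof}
We use induction on $n$. If $n=2$, then $\ia N=0$. Let $n\ge3$. Write $x_1=\yb c$ with $c\equiv e_1\bmod\ia$, and put $\alpha=1-c_1\in\ia$. In the module $N_1=N/\langle x_2,\dots,x_{n-2}\rangle$ we have $\alpha y_i=\lambda_ix_1$ for some $\lambda_i\in B$. The element $\beta=\alpha-\sum\lambda_ic_i$ annihilates the image of $x_1$ in $N_1$, so $\alpha\beta N_1=0$.

Both $\alpha$ and $\beta$ are congruent to $1$ modulo $(c_1,\dots,c_n)$. By Theorem \ref{ThQuoted}.$i$, some column $c'=c+\alpha^2\beta z$ is unimodular. We have
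$$\yb c'\in x_1+\alpha\langle x_2,\dots,x_{n-2}\rangle.$$
Replace $x_1$ by $\yb c'$. This is a product of elementary operations on $\xb$, and it preserves both hypotheses. Next replace $\yb$ by $\yb g$, where $g$ is given by Lemma \ref{LemDouble} and $ge_1=c'$. Now $y_1=x_1$, and the hypotheses still hold. By induction, $(x_2,\dots,x_n)$ and $(y_2,\dots,y_n)$ are $\E_{n-1}(B)$-equivalent in $N/Bx_1$. Adding multiples of $x_1$ to these components completes the proof.
\end{proof}

\begin{proposition}\label{PropReduction}
Reduction modulo $JN$ induces a bijection
$$\U_n(N)/\Gamma_n(B)\longrightarrow\U_n(N/JN)/\Gamma_n(S).$$
\end{proposition}

\begin{proof}
\emph{Injectivity.} As $\Gamma_n(B)$ maps onto $\Gamma_n(S)$ and $\xb$ is arbitrary, it suffices to show that $\yb\equiv\xb\bmod JN$ implies $\yb\in\xb\E_n(B)$. For $i<j$, let $\ia_{ij}$ be generated by the minors $k_ik'_j-k_jk'_i$, where $k,k'$ are relations of $\xb$. By Cramer's rule, $\ia_{ij}N\subset\langle x_l:l\ne i,j\rangle$. List these ideals as $\ia_1,\dots,\ia_q$ and put $J_l=\ia_1+\dots+\ia_l$. Then $J_0=0$ and $J_q=J$. If $\yb\equiv\xb\bmod J_lN$, apply Lemma \ref{LemCongruent} to $N/J_{l-1}N$ and $\ia_l$, after reordering the components. It shows that $\yb$ is $\E_n(B)$-equivalent to a vector congruent to $\xb$ modulo $J_{l-1}N$. We conclude by descending induction on $l$.

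\emph{Surjectivity.} We use Forster's argument \cite{For64}. Let $\yb\in N^n$ generate $N/JN$. By Nakayama's lemma, there is $\alpha\in J$ with $(1-\alpha)N\subset\langle y_1,\dots,y_n\rangle$. For a quotient $N'$ of $N$ and a prime $\ip$, let $\mu_\ip$ be the dimension of the fibre of $N'$ at $\ip$. Let $b(N')$ be the maximum of $\mu_\ip+\dim B/\ip$ over the primes with $\alpha\notin\ip$ and $\mu_\ip>0$. Put $b(N')=0$ if there are no such primes. Since $\alpha\in J$, we have $b(N)\le(n-2)+2=n$.

A prime attaining the maximum is minimal over $\Fitt_{\mu_\ip-1}(N')$, so there are finitely many of them. Any coset of $\alpha N'$ contains an element which is non-zero in the fibres at all these primes. To find one, treat the primes in turn, larger ones first, making each correction by an element of $\alpha N'$ times the product of the preceding primes. Factoring out this element lowers $b(N')$, if $b(N')>0$.

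Apply this successively to $y_1,\dots,y_n$. We obtain $\yb'\equiv\yb\bmod\alpha N$ which generates $N$ locally at every prime not containing $\alpha$. It also generates $N/\alpha N$. Hence $\yb'\in\U_n(N)$.
\end{proof}

\subsection{The determinant}
For two-generated ideals, the use of the adjugate matrix in the next proof appears in \cite[Section 3]{Guy20a}.

\begin{proposition}\label{PropDet}
Assume $J=0$. Then $\det_\xb$ induces a bijection from $\U_n(N)/\SL_n(B)$ onto $(B/I)^\times$.
\end{proposition}

\begin{proof}
Let $K$ be the module of relations of $\xb$, and let $\mathcal Y$ be the set of $n\times n$ matrices with columns in $K$. As $J=0$, the $2\times2$ minors of any $Y\in\mathcal Y$ vanish. So for every $n\times n$ matrix $g$,
\begin{equation}\label{EqDet}
\det(g+Y)=\det g+\tr(\adj(g)Y).
\end{equation}

\emph{Injectivity.} It suffices to treat a generating vector $\yb=\xb g$ with $\det g\equiv1\bmod I$. Let $\ic$ be the ideal generated by the entries of the columns $\adj(g)k$, for $k\in K$. It is the set of values of $\tr(\adj(g)Y)$ on $\mathcal Y$. Since $gB^n+K=B^n$, taking $n\times n$ minors gives $(\det g)+\ic=B$. Since $\det(g)k=g\adj(g)k$, we have $\det(g)I\subset\ic$. Therefore $I\subset\ic$. By \eqref{EqDet}, some $g+Y$ has determinant $1$, and $\yb=\xb(g+Y)$.

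\emph{Surjectivity.} Let $u\in B$ be invertible modulo $I$. Choose $j\in I$ with $(u,j)=B$, and $Y\in\mathcal Y$ with $\tr Y=j$. Put $\delta=\diag(u,1,\dots,1)$. Over $B[1/uj]$, the matrix
$$g=\bigl(1+(u^{-1}-1)j^{-1}Y\bigr)\delta$$
has determinant $1$ by \eqref{EqDet}, and satisfies $\xb g=\xb\delta$. Glue $B[1/u]^n$ to $B[1/j]^n$ along $g$. We obtain a projective module $F$ of rank $n$ with a distinguished generator of $\bigwedge^nF$. The rows $\xb\delta$ and $\xb$, on the first and second piece respectively, define an epimorphism $F\to N$. By Theorem \ref{ThQuoted}.$iii$, the module $F$ has a basis, which we scale so that its exterior product is the distinguished generator. Its image $\yb$ satisfies $\det_\xb(\yb)=u$, because $B/I$ is a quotient of $B[1/u]$.
\end{proof}

Let $H=\{g\in\GL_n(S):\det g\in T\}$. For $\yb\in\U_n(N)$, let $\Omega(\yb)\subset\SK_1(S)$ be the image under $\omega$ of the stabilizer in $H$ of $\yb\bmod JN$.

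\begin{theorem}\label{ThModules}
The map $\det_\xb$ induces a surjection
$$\U_n(N)/\Gamma_n(B)\longrightarrow(B/I)^\times/T.$$
The fibre through $\yb$ is in bijection with $\SK_1(S)/\Omega(\yb)$. The bijection sends the orbit of a vector congruent to $\yb g$ modulo $JN$, with $g\in H$, to the class of $\omega(g)$.
\end{theorem}

\begin{proof}
Fitting ideals commute with base change and $J\subset I$. So by Proposition \ref{PropReduction}, we may assume $J=0$ and $B=S$. By Proposition \ref{PropDet}, the map is onto, and the fibre through $\yb$ is $\yb H/\Gamma_n(S)$. By Proposition \ref{PropSK}, the homomorphism $\omega:H\to\SK_1(S)$ is onto, with kernel $\Gamma_n(S)$. The result follows.
\end{proof}

\section{Nielsen equivalence classes}\label{SecNielsen}

\subsection{Nielsen equivalence and the Alexander module}
We return to the extension \eqref{EqExt}, with Alexander module $N$, and set $B=\Z[C]$. All that we need about $N$ is the identity $\partial(gg')=\partial g+\sigma(g)\partial g'$ and Crowell's exact sequence of $B$-modules \cite{Cro61}:
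\begin{equation}\label{EqCrowell}
0\longrightarrow M\overset{\partial}{\longrightarrow}N\overset{\rho}{\longrightarrow}I_C\longrightarrow0,\qquad\rho(\partial g)=\sigma(g)-1.
\end{equation}
They show that $\partial$ maps $\sigma^{-1}(c)$ bijectively onto $\rho^{-1}(c-1)$ for each $c\in C$, and that $\partial\gb\in\U_n(N)$ for $\gb\in\V_n(G)$.

Let $\nu\in B$ be the sum of the elements of $C$ if $C$ is finite, and let $\nu=0$ otherwise. The annihilator of $a-1$ is $B\nu=\Z\nu$, so $I_C\simeq B/B\nu$. The rings $B$ and $B/B\nu$ are $\GE$-rings, by Theorem \ref{ThA} for infinite $C$ and by Theorem \ref{ThQuoted}.$iv$ for finite $C$.

The following theorem extends the reduction obtained in \cite[Section 3]{Guy16} for infinite $C$.

\begin{theorem}\label{ThAlexander}
For every $n\ge\max(\rk(G),2)$, the map $\partial$ induces a bijection
$$\V_n(G)/\Aut(F_n)\longrightarrow\U_n(N)/\Gamma_n(B).$$
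\end{theorem}

\begin{proof}
A Nielsen move replaces $\partial g_i$ by $-\sigma(g_i)^{-1}\partial g_i$ or by $\partial g_j+\sigma(g_j)\partial g_i$. It thus multiplies $\partial\gb$ by a matrix of $\Gamma_n(B)$, and the map is well defined. The augmentation of this matrix is the integer matrix by which the move acts on $\sigma(\gb)\in C^n$. Every element of $\GL_n(\Z)$ is a product of such integer matrices.

Call $\gb\in G^n$ \emph{reduced} if $\sigma(\gb)=(1,\dots,1,a)$. As $C$ is cyclic and $n\ge2$, every generating vector is Nielsen equivalent to a reduced one.

\emph{Surjectivity.} Let $\xb\in\U_n(N)$. The group $\E_n(B/B\nu)$ acts transitively on unimodular rows, by Theorem \ref{ThQuoted}.$ii$ if $n\ge3$ and by the $\GE$ property if $n=2$. So we may assume $\rho(\xb)=(0,\dots,0,a-1)$. Then $\xb=\partial\gb$ for a reduced $\gb$.

The subgroup $G_0$ generated by $\gb$ maps onto $C$, so $G_0\cap M$ is a submodule of $M$. Given $m\in M$, write $\partial m=\sum b_i\partial g_i$. Applying $\rho$ gives $b_n\in\Z\nu$. Moreover $\nu\,\partial g_n=\partial(g_n^{|C|})$ when $C$ is finite. Hence $m\in G_0$, and $\gb$ generates $G$.

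\emph{Injectivity.} Let $\gb,\gb'$ be reduced generating vectors with $\partial\gb'=(\partial\gb)\gamma$ and $\gamma\in\Gamma_n(B)$. Applying $\rho$ shows that the last row of $\gamma$ lies in $(0,\dots,0,1)+\nu\Z^n$. So the augmentation $\bar\gamma\in\GL_n(\Z)$ of $\gamma$ fixes $\sigma(\gb)$. Apply to $\gb$ a sequence of Nielsen moves whose integer matrix is $\bar\gamma$. The new vector is still reduced, so we may assume $\bar\gamma=1$. Since the augmentation is injective on $\Z\nu$, the last row of $\gamma$ is now exactly $(0,\dots,0,1)$.

Let $\gamma'$ be the upper left block of $\gamma$, of size $n-1$. Its determinant lies in $T$ and $B$ is a $\GE$-ring, so $\gamma'\in\Gamma_{n-1}(B)$. In the module $M$ we have
$$(g'_1,\dots,g'_{n-1})=(g_1,\dots,g_{n-1})\gamma'.$$
We also have $g_n'=mg_n$, where $m$ lies in the submodule generated by $g_1,\dots,g_{n-1}$. For $i<n$, conjugating $g_i$ by $g_n^{\pm1}$ is a product of Nielsen moves, and it multiplies $g_i\in M$ by $a^{\pm1}$. Nielsen moves can therefore multiply any component $g_j$, $j\ne i$, on the left by $\pm a^kg_i$, for any $k$. They can also multiply $g_i$ by any element of $T$. These operations first change $g_n$ into $g'_n$, and then realize $\gamma'$.
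\end{proof}

\subsection{Proofs of Theorem \ref{ThB} and of the corollaries}
If the extension splits, then $N\simeq M\oplus I_C$, with $\partial(mc)=(m,c-1)$. This applies in particular when $C$ is infinite. In that case $N\simeq M\oplus A$ and $\Fitt_i(N)=\Fitt_{i-1}(M)$, where $\Fitt_{-1}=0$.

\begin{proof}[Proof of Theorem \ref{ThB}]
By Theorem \ref{ThAlexander}, the Nielsen classes are described by Theorem \ref{ThModules}, with $B/I=\Lambda_{n-1}$ and $S=\Lambda_{n-2}$. As $N$ is generated by $r$ elements, $\Lambda_i=0$ for $i\ge r$. This gives $(i)$.

If $n=r+1$, there is a single fibre. Take $\yb=(\partial\gb_0,0)$. The module $N\otimes\Lambda_{r-1}$ is free on the image of $\partial\gb_0$. So a matrix fixing the image of $\yb$ has the same first $r$ rows as the identity, and is triangular. Hence $\Omega(\yb)=1$, which gives the bijection in $(ii)$.

The case $n=r$ gives the description in $(iii)$. If $C$ is finite, every $\SK_1(\Lambda_i)$ is trivial by Theorem \ref{ThQuoted}.$iv$. If $C$ is infinite and $r=2$, then $\Lambda_0=A$, and $\SK_1(A)=1$.
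\end{proof}

\begin{proof}[Proof of Corollaries \ref{CorC} and \ref{CorD}]
If $C$ is finite or $R=0$, then $\SK_1(R)=1$, and $\nielsen_3(G)=1$ by Theorem \ref{ThB}. Otherwise $r=2$ and $\Lambda_1=R$. Let $b$ be the identity element of $R$. If $g\in\SL_2(R)$ has first row $(u,v)$, then
$$\partial(u,v,a)=\partial(b,0,a)\diag(g,1)\quad\text{in }(N\otimes R)^3.$$
As in the previous proof, $\Omega(\partial(b,0,a))=1$. So the bijection of Theorem \ref{ThModules} sends the class of $(u,v,a)$ to the Mennicke symbol $\omega(g)$. Every element of $\SK_1(R)$ arises in this way, by Proposition \ref{PropSK}. This proves Corollary \ref{CorC}.

For $\Z\wr\Z$ we have $\Lambda_1=A$, with $A^\times=T$ and $\SK_1(A)=1$. Corollary \ref{CorD} follows from Theorem \ref{ThB}.
\end{proof}

For a group $R\rtimes C$ of rank two, Theorem \ref{ThB}.$iii$ gives $\nielsen_2=|(R/\nu R)^\times/T|$ in all cases. The count in \cite[Section 4.1]{Guy16} has an additional factor $\max(\varphi(|C|)/2,1)$ when $C$ is finite and the abelianization is infinite. That factor should be omitted: the group $\Z\times\Z/5\Z$ has two classes of pairs, not four.

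\begin{proof}[Proof of Corollary \ref{CorE}]
We may assume $k\ge3$. Let $\mO$ be the ring of integers of the totally imaginary field $F=\Q(e^{2\pi i/k},\sqrt[3]2)$. For an integer $q\ge1$, let $\SL(\mO,q)$ and $\E(\mO,q)$ be the stable congruence subgroup and the relative elementary subgroup of level $q$. We use three results of Bass, Milnor and Serre \cite[Theorems 3.6 and 4.1]{BMS67}.
\begin{itemize}
\item For a suitable $q$, which we fix, the group $\SL(\mO,q)/\E(\mO,q)$ is isomorphic to the group of roots of unity of $F$.
\item For every positive multiple $q'$ of $q$, the group $\SL(\mO,q')$ maps onto this quotient.
\item $\SL(\Z,q)=\E(\Z,q)$.
\end{itemize}

The field $F$ is not a CM field, since its subfield $\Q(\sqrt[3]2)$ is neither totally real nor CM. So all its proper subfields have smaller unit rank. Hence there is a unit $\alpha\equiv1\bmod q\mO$ with $F=\Q(\alpha)$. The order $R=\Z[\alpha]=\Z[\alpha^{\pm1}]$ satisfies $q'\mO\subset R\subset\Z+q\mO$ for some multiple $q'$ of $q$. Therefore $\E(R)\subset\E(\mO,q)\SL(\Z)$, and
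$$\E(R)\cap\SL(\mO,q)\subset\E(\mO,q)\SL(\Z,q)=\E(\mO,q).$$
It follows that the image of $\SL(\mO,q')$ in $\SK_1(R)$ has at least $k$ elements. The additive group of $R$ is free of finite rank, and Corollary \ref{CorC} applies to $R\rtimes_\alpha\Z$.
\end{proof}

\end{document}
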